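\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\e}{\varepsilon}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\md}{\operatorname{md}}
\newcommand{\df}{\operatorname{def}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\av}{\operatorname*{av}}
\newcommand{\CAT}{{\rm CAT}(0)}

\begin{document}

\title[Optimal isoperimetric stability]{Optimal stability of the isoperimetric characterization of non-positive curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
If a length space satisfies the Euclidean isoperimetric inequality for curves up to a factor $1+\e$, then its closed curves are majorized by convex plane curves up to a relative error $O(\e^{1/2})$, and its triangles are thin up to a relative error $O(\e^{1/4})$. Both exponents are optimal. For Riemannian manifolds the optimal exponents are $2/3$ and $1/3$. Complete spaces of this kind are contractible when $\e$ is small, whereas some spheres have isoperimetric constant below $1/2\pi$.
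\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main result}
The filling area of a closed Lipschitz curve in a metric space $X$ is the infimum of the parametrized Hausdorff areas of the Lipschitz discs which it bounds. Let $\delta_X(r)$ be the supremum of the filling areas of curves of length at most $r$. We study spaces with
\begin{equation}\label{iso}
\delta_X(r)\le \frac{1+\e}{4\pi}\,r^2\qquad\text{for all } 0<r<r_0,
\end{equation}
where $\e\ge0$ and $r_0\in(0,\infty]$.

Let $\gamma:\R/L\Z\to X$ be parametrized by arclength. Its \emph{defect} $\df(\gamma)$ is the infimum of all $e\geq0$ for which some closed convex curve $\bar\gamma:\R/L\Z\to\R^2$, parametrized by arclength, satisfies
$$d(\gamma(s),\gamma(t))\le|\bar\gamma(s)-\bar\gamma(t)|+e\qquad\text{for all }s,t.$$
A segment traversed twice counts as a convex curve. By Reshetnyak's majorization theorem \cite{Res} and the four-point criterion \cite[II.1.11]{BH}, a complete length space is $\CAT$ exactly when all defects vanish.

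\begin{thm}\label{main}
There is an absolute constant $c$ with the following property. If a length space $X$ satisfies \eqref{iso}, then every closed curve $\gamma$ in $X$ of length $L<r_0$ satisfies
$$\df(\gamma)\le c\,\e^{1/2}L.$$
If \eqref{iso} holds for the inscribed Riemannian area, then $\df(\gamma)\le c\,\e^{2/3}L$.
\end{thm}

Neither completeness nor local compactness is assumed. The inscribed Riemannian area is recalled in Section \ref{basics}. In Riemannian manifolds of any dimension it equals the Hausdorff area, and we refer to the second assertion as the \emph{Riemannian case}.

\begin{cor}\label{tri}
Let a length space $X$ satisfy \eqref{iso}. If $p,q$ lie on a geodesic triangle of perimeter $L<r_0$ and $\bar p,\bar q\in\R^2$ are their comparison points, then
$$d(p,q)\le|\bar p-\bar q|+c\,\e^{1/4}L.$$
In the Riemannian case the error is at most $c\,\e^{1/3}L$.
\end{cor}

\begin{thm}\label{sharp}
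For all small $\e>0$, the four bounds in Theorem \ref{main} and Corollary \ref{tri} are attained up to absolute factors, with $r_0=\infty$. The examples are Finsler strips and, in the Riemannian case, complete Riemannian planes.
\end{thm}

For $\e=0$ and proper spaces, Theorem \ref{main} is the characterization of $\CAT$ spaces due to Lytchak and Wenger \cite[Theorem 1.1]{LW}. Stadler and Wenger \cite{SW} removed properness, and Ikonen and Wenger \cite{IW} gave another proof by showing that Dehn functions are stable under ultralimits. For $\e>0$, the closest result is Wenger's \cite[Theorem 1.3]{W19}: in proper geodesic spaces the relative error in Corollary \ref{tri} tends to zero with $\e$. Stability statements for non-proper spaces are in \cite{SW,IW}. These stability results come from ultralimits and provide no rate.

\subsection{Main idea}
In \cite{LW} one solves the Plateau problem and proves that the solution is intrinsically $\CAT$. For $\e>0$ a minimal disc need not have any upper curvature bound. Instead we build a flat surface from the boundary values of the disc, and we show that its conformal factor almost dominates a mollification of the conformal factor of the disc. Since only averages enter, almost minimal discs suffice. In particular, we obtain a proof of the case $\e=0$ which needs neither a solution of the Plateau problem nor ultralimits.

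\subsection{Main steps}
First, the tangent norms are shown to be Euclidean up to an error $\sigma=O(\e^{1/2})$. This yields an approximate conformal factor $f$ on the upper half-plane. Following Beckenbach and Rad\'o \cite{BR}, we then apply the isoperimetric inequality to round discs, and find that $fe^{-h}$ is almost subharmonic for harmonic $h$.

At the boundary we use discs from which a cap of angle $2\theta$ has been cut off. Such domains appear in \cite[Section 15.2]{LW}. We average over their positions and over about $1/\theta$ scales. The errors caused by non-Euclidean norms cancel between the scales, and the total error is $\sigma+\theta^2+\e/\theta$. The choice $\theta=\e^{1/3}$ explains both exponents. Finally, a maximum principle carries the boundary estimate into the interior.

\subsection{Topological consequences}
Lytchak and Wenger asked whether an isoperimetric constant between $\frac1{4\pi}$ and $\frac1{2\pi}$ restricts the topology of a space \cite[Remark 1.5]{LW}. The answer depends on the constant.

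\begin{thm}\label{top}
\begin{enumerate}
\item There is $\e_0>0$ such that every complete length space satisfying \eqref{iso} with $\e=\e_0$ and $r_0=\infty$ is an absolute retract. In particular, it is contractible.
\item Let $C>\frac9{20\pi}$. The boundary $\Sigma$ of a regular simplex of sufficiently large dimension, with its length metric, satisfies $\delta_\Sigma(r)\le Cr^2$ for all $r$.
\end{enumerate}
\end{thm}

Part (1) does not need the rate in Corollary \ref{tri}. For proper spaces, our argument would also derive it from \cite{W19}.

\subsection{Structure of the paper and final comments}
Part I proves Theorem \ref{main} and Corollary \ref{tri}. Part II proves Theorems \ref{sharp} and \ref{top}.

\begin{rem}
As in \cite{LW}, one may start with any metric space $X$ whose points are joined by rectifiable curves. Lipschitz curves and discs in $X$ remain Lipschitz for the induced length metric, with the same lengths and areas. So Theorem \ref{main} applies to that metric.
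\end{rem}

\begin{rem}
We do not treat non-zero curvature bounds, and we do not determine the best $\e_0$ in Theorem \ref{top}. By part (2), it is at most $4/5$.
\end{rem}

\bigskip
\centerline{\bf Part I. Almost minimal discs.}

\section{Basics on area and majorization}\label{basics}

\subsection{Notation}
The letter $c$ denotes absolute constants, which may change from line to line. The constants implicit in $\lesssim$, $\asymp$ and $O(\cdot)$ are absolute too. Mean values are denoted by $\av$. Points of the upper half-plane $\HH$ are written as $z=x+iy$, and functions on $\HH$ are extended by zero. We fix a smooth non-increasing function $\beta$ on $[0,\infty)$ with $\beta=1$ on $[0,\frac12]$ and $\beta=0$ on $[1,\infty)$.

In proving Theorem \ref{main} we may assume that $\e$ is positive and smaller than any given absolute constant. Put $\Lambda=\log(1/\e)$. The symbol $\e_1$ stands for any quantity of the form $c\,\e^{3/4}\Lambda^c$. Thus $\e_1\le\e^{2/3}$.

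\subsection{Area}
By \cite{Kir}, a Lipschitz map $u:\bar D\to X$ of the unit disc has at almost every $z$ a metric differential. This is a seminorm $\md u_z$ with
$$d(u(z+a),u(z+b))=\md u_z(a-b)+o(|a|+|b|).$$
We have $\Area(u)=\int J(\md u_z)\,dz$, where $J(N)=(\av_{S^1}N^{-2})^{-1}$ for norms and $J(N)=0$ for degenerate seminorms. For the inscribed Riemannian area, one first replaces a norm $N$ by the Euclidean norm $N'\ge N$ with least $J(N')$.

\subsection{The defect}
\begin{lem}\label{sample}
Let $\gamma$ be a closed curve of length $L$ and $x_j=\gamma(jL/n)$, $j\in\Z/n\Z$. Suppose that points $p_j$ of a $\CAT$ space $Y$ satisfy $d(p_j,p_{j+1})\le L/n$ and $d(x_i,x_j)\le d(p_i,p_j)+e$. Then $\df(\gamma)\le e+2L/n$.
\end{lem}

\begin{proof}
In $Y\times\R$, join consecutive points $p_j$ by curves of length exactly $L/n$. The resulting closed curve has defect $0$ by Reshetnyak's theorem. Every parameter is within $L/2n$ of some $jL/n$.
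\end{proof}

\begin{lem}\label{jordan}
If $\df(\gamma)\le a\,\ell(\gamma)$ for all Jordan curves of length $\ell(\gamma)<r_0$ in a length space, then the same holds for all closed curves of length less than $r_0$.
\end{lem}

\begin{proof}
If a double point splits $\gamma$ into loops $\gamma_1,\gamma_2$, then $\df(\gamma)\le\df(\gamma_1)+\df(\gamma_2)$. To see this, glue two planes at a point and let $n\to\infty$ in Lemma \ref{sample}. By induction, the claim holds for closed edge paths in finite graphs embedded in $X$.

For general $\gamma$, we join consecutive points $x_j$ by arcs $\alpha_j$ whose lengths are arbitrarily close to the distances, and whose union is a finite graph. They are chosen inductively. Follow an almost shortest arc until it first meets an earlier arc $\alpha_i$, run along $\alpha_i$ to the last point of the new arc on $\alpha_i$, and continue in the same way with the remaining earlier arcs. Then erase loops. This adds finitely many edges, and the excess of length over distance is at most the sum of the excesses of the arcs used. Now apply the claim to the concatenation of the $\alpha_j$, shrink its convex curve slightly, and use Lemma \ref{sample} with $n\to\infty$.
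\end{proof}

The next lemma reduces Corollary \ref{tri} to Theorem \ref{main}.

\begin{lem}\label{root}
Let $0<a\le1$. Let a closed curve $\gamma$ of length $L$ with $\df(\gamma)<aL$ consist of three sides, each at most $aL$ longer than the distance between its ends. Then $d(p,q)\le|\bar p-\bar q|+c\sqrt a\,L$ for $p,q\in\gamma$. Here $\bar p,\bar q$ divide the sides of the comparison triangle of the vertices in the same ratios as $p,q$.
\end{lem}

\begin{proof}
Each of the three arcs of $\bar\gamma$ is at most $2aL$ longer than its chord. Hence its points lie within $c\sqrt aL$ of the points dividing the chord in the same ratio. In a Euclidean triangle, the squared distance between points dividing the sides in given ratios is a linear function of the squared side lengths, with bounded coefficients. It therefore changes by $O(aL^2)$ when we pass from the triangle of chords to the comparison triangle.
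\end{proof}

\section{The approximate conformal factor}

From now on $X$ is as in Theorem \ref{main}.

\subsection{Tangent norms}
The first lemma follows the arguments of \cite[Theorem 5.1]{W08} and \cite[Section 3]{W19}.

\begin{lem}\label{tangent}
If a metric differential $N=\md u_z$ is a norm, then every convex body $K\subset\R^2$ satisfies
\begin{equation}\label{normiso}
4\pi J(N)\,|K|\le(1+\e)\,\ell_N(\partial K)^2.
\end{equation}
\end{lem}

\begin{proof}
We may assume that $K$ is a polygon. Take a linear injection $\iota:\R^2\to\ell^\infty_m$ whose induced norm $N'\le N$ is close to $N$, and a fine subdivision $(a_j)$ of $\partial K$ which includes the vertices. For $r\to0$, join the points $u(z+ra_j)$ to a closed curve of length $r\ell_N(\partial K)+o(r)$, and fill it using \eqref{iso}. The assignment $u(z+ra_j)\mapsto\iota(a_j)$ extends to a $(1+o(1))r^{-1}$-Lipschitz map $X\to\ell^\infty_m$. The image of the filling becomes a filling of $\iota(\partial K)$ after we cone off one small loop for each interval of the subdivision. The total area of these cones tends to zero with the mesh. By the theorem of Burago and Ivanov \cite{BI}, a planar disc in a normed space minimizes the Hausdorff area among Lipschitz discs with the same boundary. This gives \eqref{normiso} with $J(N')$ on the left. Let $N'\to N$.
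\end{proof}

We need the following form of the stability of the planar Blaschke--Santal\'o inequality; compare \cite{Iva}. We regard $S^1$ as a subset of $\mathbb C$.

\begin{lem}\label{santalo}
Let a norm $N$ satisfy \eqref{normiso} for all $K$. After an area preserving linear change of coordinates, its mean $f=\av_{S^1}N$ satisfies
$$\av_{v\in S^1}N(v)v^2=0,\qquad \max_{S^1}|N-f|\lesssim\e^{1/2}f,\qquad f^2\le(1+c\e)J(N).$$
\end{lem}

\begin{proof}
Choose the coordinates which minimize $f$, and multiply $N$ by a constant so that $f=1$. Write $N(v)=\int|\langle v,w\rangle|\,dm(w)$, with a positive measure $m$ on $S^1$ of mass $\pi/2$. The first variation shows that $\int\langle v,w\rangle^2dm(w)=\pi/4$ for all $v\in S^1$. Thus $N\ge\pi/4$ on $S^1$, and the second Fourier coefficients of $m$ and $N$ vanish. So $u=N-1$ has only frequencies $|k|\ge4$, and $Q:=\av (u')^2\ge16\av u^2$.

The body $K$ with support function $v\mapsto N(iv)$ has $\ell_N(\partial K)=2|K|$ and $|K|=\pi\av(N^2-(N')^2)$. From $N^{-2}\le1-2u+8u^2$ and \eqref{normiso} we obtain
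$$1-\tfrac12Q\le J(N)\le(1+\e)\big(1-\tfrac{15}{16}Q\big).$$
Hence $Q\lesssim\e$, which implies both estimates.
\end{proof}

Let $\sigma$ be a sufficiently large absolute multiple of $\e^{1/2}$. In the Riemannian case let $\sigma=\e$ instead. Put
$$\eta=\sigma+\e^{2/3}.$$
A seminorm $N$ with mean $f$ is called \emph{round} if
$$\max_{S^1}|N-f|\le\sigma f\qquad\text{and}\qquad\Big|\av_{v\in S^1}N(v)v^2\Big|\le\e f.$$
Round seminorms form a closed convex cone, invariant under conformal linear maps.

\subsection{A limit of almost minimal discs}
By Lemma \ref{jordan}, it suffices to prove $\df(\gamma)\lesssim\eta L$ for a Jordan curve $\gamma$ of length $L<r_0$. We fix such a curve.

A \emph{domain} will be a bounded Jordan domain $\Omega\subset\HH$ whose boundary is piecewise smooth and without cusps. A statement holds for \emph{almost every} domain if, for some Borel function $G\ge0$ in $L^2(\HH)$, it holds whenever $\int_{\partial\Omega\cap\HH}G\,ds<\infty$. By Fubini's theorem, it then holds for almost all parameters in each family of domains used below.

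\begin{prop}\label{data}
There are a measurable field of round seminorms $N_z$ on $\HH$, with means $f\in L^2(\HH)$, and a non-atomic measure $\mu$ of mass $L$ on $\R$, with the following properties.
\begin{enumerate}
\item For almost every domain $\Omega$, with unit tangent $\tau$ along $\partial\Omega$,
\begin{equation}\label{key}
\sqrt{4\pi}\,\|f\|_{L^2(\Omega)}\le(1+c\e)\Big(\int_{\partial\Omega\cap\HH}N(\tau)\,ds+\mu(\partial\Omega\cap\R)\Big).
\end{equation}
\item For each $p\in X$ there is a bounded Sobolev function $g$ on $\HH$ with $|\nabla g|\le(1+\sigma)f$ and with trace $x\mapsto d\big(p,\gamma(\mu(-\infty,x])\big)$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $u=u_k$ be a Lipschitz filling of $\gamma$ whose area is within $1/k$ of the infimum. For almost every $z\in D$ there are an inner product $\mathfrak g_z$ of determinant one and a norm $N_z\ge\md u_z$ which is round with respect to $\mathfrak g_z$ and has squared mean at most $(1+c\e)J(\md u_z)+1/k$. Indeed, where $\min_{S^1}\md u_z$ is small enough in terms of $k$ and the Lipschitz constant of $u$, we take a Euclidean norm of Jacobian $1/k$. Elsewhere we take $\md u_z$ and use Lemmas \ref{tangent} and \ref{santalo}, or, in the Riemannian case, the Euclidean norm which defines the Jacobian.

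The $\mathfrak g_z$ range in a compact set, and the stated properties survive a change of $\mathfrak g_z$ by a small multiple of $\e$. So we may take $z\mapsto\mathfrak g_z$ measurable with finitely many values. Replace it by a smooth field $\mathfrak g$, with values in a fixed compact set, which differs from it on a set of very small measure. On that set, let $N_z$ be a fixed large multiple of the norm of $\mathfrak g$.

Uniformize $(\bar D,\mathfrak g)$ by $\bar\HH\cup\{\infty\}$, so that $\infty,0,1$ correspond to the parameters $0,L/3,2L/3$ of $\gamma$. This gives round norms $N^k\ge\md u_k$ on $\HH$ whose means satisfy $\int_\Omega f_k^2\le(1+c\e)\Area(u_k|_\Omega)+c/k$. Let $\mu_k$ be the length measure of $u_k|_\R$. The closure of a domain is biLipschitz to $\bar D$, so $u_k|_\Omega$ can be replaced by any other filling of $u_k|_{\partial\Omega}$. Hence
$$\Area(u_k|_\Omega)\le\tfrac{1+\e}{4\pi}\,\ell(u_k|_{\partial\Omega})^2+\tfrac1k .$$
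(If this length exceeds $L$, use the bound on the total area instead.) Thus $(N^k,\mu_k)$ satisfies \eqref{key} up to an additive error $ck^{-1/2}$.

We have $\|f_k\|_2\lesssim L$ for large $k$, and $\gamma$ is a Jordan curve. By the Courant--Lebesgue lemma and the three-point normalization, the boundary parametrizations are equicontinuous on $\R\cup\{\infty\}$. Along a subsequence, the distribution functions of $\mu_k$ therefore converge uniformly to that of a non-atomic measure $\mu$ of mass $L$.

The $N^k$ are bounded in the Hilbert space $L^2(\HH;W^{1,2}(S^1))$. By Mazur's lemma, convex combinations $\tilde N^k$ of their tails converge to some $N$, so fast that $\sum_k\max_{S^1}|\tilde N^k-N|\in L^2(\HH)$. Inequality \eqref{key} is preserved under convex combinations, so (1) follows. For (2), take a weak limit of the same convex combinations of the functions $d(p,u_k)$.
\end{proof}

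Limits of minimizing sequences along almost every curve are also used in \cite{SW}. In the rest of Part I, the space $X$ enters only through Proposition \ref{data}.

\section{Integral inequalities}

Inequality \eqref{key} is conformally invariant. We state some lemmas at unit scale and later apply them at other scales.

\subsection{Rough bounds}
For $v\in\R$ and $j\in\Z$ let $A_{v,j}=\{2^j\le|z-v|\le2^{j+1}\}$.

\begin{lem}\label{annuli}
For every $v\in\R$ we have $\sum_j\|f\|_{L^2(A_{v,j})}\lesssim L$.
\end{lem}

\begin{proof}
Call the summands $a_j$. In $A_{v,j}$, a positive proportion of the semicircles about $v$ have $N$-length $\lesssim a_j$. Applying \eqref{key} to half-annuli, we get for $m\ge1$
$$m^{-1/2}\sum_{|i-j|<m}a_i\lesssim a_{j-m}+a_{j+m}+\sum_{|i-j|\le m}\mu(A_{v,i}).$$
For $0<s<1/m$, the finite quantity $S=\sum_je^{-s|j|}a_j$ therefore satisfies $\sqrt m\,S\lesssim S+mL$. Fix $m$ large and let $s\to0$.
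\end{proof}

\begin{lem}\label{layer}
Let $B=B(0,4)$. For $0<r\le\frac14$,
$$\frac1r\int_{[-2,2]\times[0,r]}f\lesssim\mu(B)+r^{1/4}\|f\|_{L^2(B)}.$$
\end{lem}

\begin{proof}
Fix $|x|\le2$ and set $a(r)=\|f\|_{L^2(B(x,r))}$ and $m(r)=\mu(B(x,r))$. For half-discs, \eqref{key} and the Cauchy--Schwarz inequality give $\sqrt{4\pi}\,a\le(1+c\sigma)(\sqrt{\pi r(a^2)'}+m)$. Hence $a^2\le\frac25r(a^2)'+m^2$, that is, $(r^{-5/2}a^2)'\ge-\frac52r^{-7/2}m^2$. By integration,
$$a(r)\lesssim r^{5/4}a(1)+\sum_{k\ge0,\ 2^kr\le2}2^{-5k/4}\,m(2^kr).$$
Integrate this over $x\in[-2,2]$, and note that the integral of $f$ in the statement is $\lesssim\int_{-2}^2\|f\|_{L^2(B(x,2r))}\,dx$.
\end{proof}

\subsection{Almost subharmonic functions}
\begin{lem}\label{interior}
Let $h$ be harmonic on $B(z,3r)\subset\HH$, with $r|\nabla h|\le\frac1{100}$. Let $\varphi\ge0$ be smooth and supported in $\bar B(z,r)$, with $|D^j\varphi|\lesssim r^{-j}$ for $j\le12$. Then
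$$\int fe^{-h}\Delta\varphi\ge-\e_1\av_{B(z,2r)}fe^{-h}.$$
\end{lem}

\begin{proof}
Normalize $z=0$, $r=1$ and $h(0)=0$. The holomorphic map $\Phi$ with $\Phi(0)=0$, $\Phi'(0)=1$ and $|\Phi'|=e^h$ is injective and transforms $f$ into $fe^{-h}$. It maps $B(0,1)$ into $B(0,\frac54)$, and the image of $B(0,2)$ contains $B=B(0,\frac74)$. Since $\Delta\varphi\,dx\,dy$ is conformally invariant, it suffices to prove $\int f\Delta\varphi\ge-\e_1\int_Bf$ for $\varphi$ supported in $B(0,\frac54)$.

\emph{Step 1.} Let $0<\delta\lesssim1$ and $s=\e^{1/8}\delta$. Let $S_s$ and $A_s$ be the operators of averaging over circles and discs of radius $s$. Suppose that $q\ge0$ is supported in $B(0,\frac53)$, with $|D^jq|\lesssim\delta^{2-j}$ for $j\le8$. By \eqref{key}, for almost all $z$ in this ball,
$$A_sf(z)\le(1+c\e)\av_{v\in S^1}N_{z+sv}(iv).$$
Multiply by $q(z)$ and integrate. Replacing $N$ by $f$ on the right produces the error $\int\av_v(N_z(iv)-f(z))\,q(z-sv)\,dz$. Expand $q(z-sv)$ in powers of $s$. The terms of order $0$, $1$ and $3$ vanish, because $N_z-f(z)$ is even and has mean zero. By roundness, what remains of the integrand is $O(\e s^2+\sigma s^4\delta^{-2})f(z)$. The factor $1+c\e$ costs $O(\e\delta^2)f(z)$. Therefore
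\begin{equation}\label{onescale}
s^{-2}\int f\,(S_s-A_s)q\ge-c\,\e^{3/4}\int_Bf.
\end{equation}

\emph{Step 2.} Let $\psi\ge0$ be supported in $B(0,\frac32)$, with $|D^j\psi|\lesssim\delta^{-j}$ for $j\le12$. For $q$ as above, Taylor's formula gives
$$8s^{-2}(S_s-A_s)q=\Delta(1+c_1s^2\Delta+c_2s^4\Delta^2)q+O(\e^{3/4})$$
with absolute constants $c_1,c_2$. Let $1+c_1't+c_2't^2$ be the inverse of $1+c_1t+c_2t^2$ modulo $t^3$. With a fixed cutoff function $\chi_1$ equal to $1$ on $B(0,\frac32)$, put
$$q=\delta^2\big[(1+c_1's^2\Delta+c_2's^4\Delta^2)\psi^6+c\,\e^{3/4}\chi_1\big].$$
We have $|s^2\Delta\psi^6|\lesssim\e^{1/4}\psi^4$ and $|s^4\Delta^2\psi^6|\lesssim\e^{1/2}\psi^2$. By Young's inequality, $q\ge0$ if $c$ is large. So \eqref{onescale} yields
\begin{equation}\label{sixth}
\int f\,\Delta(\delta^2\psi^6)\ge-c\,\e^{3/4}\int_Bf.
\end{equation}

\emph{Step 3.} We decompose $\varphi$ according to its size, in the spirit of \cite{FP}. Fix a smooth $b\ge0$ supported in $[\frac14,4]$ with $\sum_{k\in\Z}4^{-k}b(4^kt)^6=t$ for $t>0$. It is obtained by normalizing any such bump function which is positive on $[\frac12,2]$. Let $\chi_0$ be a cutoff function supported in $B(0,\frac32)$ and equal to $1$ on $B(0,\frac54)$, and set $\psi_k=\chi_0\cdot b(4^k(\varphi+\e))$. Then
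$$\varphi+\e\chi_0^6=\sum_k4^{-k}\psi_k^6 .$$
There are $O(\Lambda)$ non-zero terms, all with $2^{-k}\lesssim1$. Since $\varphi\ge0$ has bounded Hessian, $|D\varphi|^2\lesssim\varphi$. The chain rule now gives $|D^j\psi_k|\lesssim2^{jk}$ for $j\le12$. Sum the inequalities \eqref{sixth} with $\delta=2^{-k}$.
\end{proof}

\subsection{The boundary inequality}
\begin{lem}\label{boundary}
Let $\chi\ge0$ be smooth and supported in $[-1,1]$, with $\|\chi\|_{C^{12}}\lesssim1$. Let $0<t\le\e^2$, and let $p$ be a smooth probability density supported in $[2t,4t]$, with $|p^{(j)}|\le\Lambda^ct^{-j-1}$ for $j\le12$. Put $B=B(0,4)$ and $E=\mu(B)+t^{1/8}\|f\|_{L^2(B)}$. Then
$$\int_\HH\chi(x)p(y)f\le\int\chi\,d\mu+c\,\eta E.$$
\end{lem}

\begin{proof}
By Lemma \ref{layer},
\begin{equation}\label{rough}
\int_{[-2,2]\times[0,r]}f\lesssim rE\qquad\text{for }r\lesssim\sqrt t.
\end{equation}
This bound also ensures that the integrals and sums below converge absolutely.

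\emph{Step 1: a truncated disc.} Let $\theta=\e^{1/3}$, $K=B(i\cos\theta,1)\cap\HH$ and $\Gamma=\partial K\cap\HH$. Let $\nu$ be the image under the height function of the signed measure $\frac1\pi\mathcal L^2|_K-\frac1{2\pi}\mathcal H^1|_\Gamma$. Its total mass is $\frac1\pi\sin\theta\cos\theta$. Its density is $\frac1\pi(2\xi-1/\xi)$, where $2\xi$ is the width of $K$ at the given height. Thus the density is first negative, then positive, then negative, and $|\nu|([0,s])\lesssim\sqrt s$.

The function $b\mapsto\int s^{-b}d\nu(s)$ has uniformly bounded second derivative on $[0,\frac14]$. As $\theta\to0$, its derivative at $0$ tends to $\av_{\partial B(i,1)}\log y-\av_{B(i,1)}\log y$, which is negative by strict concavity. Hence there is $b\asymp\theta$ with
\begin{equation}\label{neutral}
\int s^{-b}\,d\nu(s)=0.
\end{equation}
Define
$$w(r)=(r/t)^b\beta(r/t),\qquad k(y)=\frac1y\int w(y/s)\,d\nu(s).$$
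Then $k$ is supported in $[0,2t]$ and
$$k_0:=\int k=\frac{\sin\theta\cos\theta}{\pi}\int w(r)\,\frac{dr}r\asymp1.$$
By \eqref{neutral}, $yk(y)=(y/t)^b\int s^{-b}(\beta(y/ts)-1)\,d\nu(s)$, and the integrand vanishes for $s>2y/t$. Therefore
\begin{equation}\label{kbound}
|y^{j+1}k^{(j)}(y)|\lesssim(y/t)^{1/2}\qquad(j\le12).
\end{equation}

We claim that $\int_0^yk\ge0$ for all $y$. The function $w$ is a positive superposition of functions $r^b1_{\{r\le t'\}}$, so it suffices to treat these. For them, $k(y)=y^{b-1}\int_{s\ge y/t'}s^{-b}d\nu$. By \eqref{neutral} and the sign pattern of $\nu$, this is first positive and then negative. Its total integral is positive, so the claim follows.

\emph{Step 2: averaging.} Since $|K|\le\pi$, inequality \eqref{key} gives, for almost all $(x,r)$,
$$\frac1\pi\int_Kf(x+r\zeta)\,d\zeta\le\frac{1+c\e}{2\pi}\Big(\int_\Gamma N_{x+r\zeta}(\tau_\zeta)\,|d\zeta|+\frac{\mu(B(x,r\sin\theta))}r\Big).$$
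Integrate against $\chi(x)w(r)\,dx\,dr/r$. In each term, replace $\chi(x)$ by the value of $\chi$ at the abscissa where $f$, $N$ or $\mu$ is evaluated. This changes $\chi$ by $O(r)$, and so costs $O(tE)$ by \eqref{rough}. Dropping the factor $1+c\e$ costs $O(\e E/b)$, again by \eqref{rough}. With $a(y,v)=\int\chi(x)(N_z(v)-f(z))\,dx$ we arrive at
$$\int_\HH\chi(x)k(y)f\le\frac{k_0}{\cos\theta}\int\chi\,d\mu+I+c\,\e^{2/3}E,$$
where
$$I=\frac1{2\pi}\int_\Gamma\int_0^\infty a(y,\tau_\zeta)\,w\Big(\frac y{\operatorname{Im}\zeta}\Big)\frac{dy}y\,|d\zeta|.$$

On each dyadic interval meeting $(0,2t]$ we have $\int\max_v|a(y,v)|\,dy/y\lesssim\sigma E$. The total variation of $w$ is at most $2$. Hence replacing $w(y/\operatorname{Im}\zeta)$ by $w(y)$ changes $I$ by at most
$$c\,\sigma E\int_\Gamma(1+|\log\operatorname{Im}\zeta|)\,|d\zeta|\lesssim\sigma E.$$
Now $a(y,\cdot)$ has mean zero, and $\tau_\zeta$ runs through all of $S^1$ except for an arc of length $2\theta$. So after the replacement the integral is $O(\theta\sigma E/b)=O(\sigma E)$. We conclude that
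\begin{equation}\label{signed}
\frac1{k_0}\int_\HH\chi(x)k(y)f\le\int\chi\,d\mu+c\,\eta E.
\end{equation}

\emph{Step 3: changing the profile.} Define $\Psi$ by $\Psi''=k/k_0-p$ and $\Psi(0)=\Psi'(0)=0$. By Step 1, $\Psi$ is non-decreasing, and it is constant on $[4t,\infty)$. By \eqref{kbound}, $|y^j\Psi^{(j)}|\le\Lambda^c\,y\min\{\sqrt{y/t},t/y\}$ for $j\le12$. The function $\varphi=\chi(x)\Psi(y)\beta(y/\sqrt t)$ is non-negative, and
$$\Delta\varphi=\chi(x)\Psi''(y)+O(1)\,1_{[-1,1]\times[0,\sqrt t]}.$$
Decompose $\varphi$ by a Whitney partition of unity of $\HH$, and apply Lemma \ref{interior} with $h=0$ to each piece. By \eqref{rough}, the pieces in the dyadic layer at height $y$ cause a total error of at most $\e_1\min\{\sqrt{y/t},t/y\}E$. These errors sum to $\e_1E$. Thus $\int\chi\Psi''f\ge-(\e_1+c\sqrt t)E$. Together with \eqref{signed}, this proves the lemma.
\end{proof}

\section{A flat comparison surface}

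\subsection{Setting}
Let $n=\lceil1/\e\rceil$. Choose $V=\{v_1,\dots,v_{n-1}\}\subset\R$ with $\mu(-\infty,v_j]=jL/n$, and put $v_0=\infty$. Define
$$R(z)=\dist(z,V),\qquad U=\{z\in\HH: y>\e^2R(z)\}.$$
The boundary of $U$ is the graph of $\e'R|_\R$, where $\e'=\e^2(1-\e^4)^{-1/2}$. The points $v_j$ divide it into $n$ arcs.

\begin{lem}\label{harm}
There are an absolute constant $A\ge1$ and a harmonic function $h$ on $\HH$, continuous on $\bar\HH\setminus V$, with the following properties.
\begin{enumerate}
\item At every $z\in\HH$ we have $y|\nabla h|\lesssim\Lambda$, $R|\nabla h|\le\e^{-A}$ and $\|fe^{-h}\|_{L^2(B(z,R/2))}\le\e^{-A}R$.
\item Let $x\in\R\setminus V$ and $\lambda\asymp\e^3R(x)$. If $\psi\ge0$ is supported in $[x-\lambda,x+\lambda]$ and $|\psi'|\lesssim\lambda^{-2}$, then $\int\psi e^{-h}d\mu\le\int_\R\psi+c\e$.
\item In the metric $e^h|dz|$, each of the $n$ arcs of $\partial U$ has length at most $(1+c\e\Lambda)L/n$. Moreover, $R\,e^h\to0$ as $z\to v_j$, for every $j$.
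\end{enumerate}
\end{lem}

\begin{proof}
Put $\hat z=x+iR(z)$, and let $d_\HH$ be the hyperbolic distance. Define
$$E(z)=\sum_{v\in V}\sum_{j\in\Z}e^{-d_\HH(\hat z,\,v+2^ji)/2}\big(\|f\|_{L^2(A_{v,j})}+\mu(A_{v,j})\big).$$
Taking for $v$ the point of $V$ nearest to $z$, we see that
\begin{equation}\label{Ebound}
\|f\|_{L^2(B(z,R/2))}+\mu(B(z,R/2))\lesssim E(z).
\end{equation}
By Lemma \ref{annuli}, the brackets in the definition of $E$ have sum $\lesssim nL$. Hence $E(z)\to0$ as $z\to v_j$. Since $\int_\R e^{-d_\HH(\hat x,\zeta)/2}\,dx/R(x)\lesssim n$ for each $\zeta\in\HH$, we also get $\int_\R E/R\lesssim n^2L$. The function $h_0=\log(E/R)$ satisfies $|h_0(z)-h_0(z')|\le\frac32d_\HH(\hat z,\hat z')$.

Let $\mu'=\mu+\e^4(E/R)\,dx$. The added mass is $\lesssim\e L/n$. Take a smooth Whitney partition of unity $(\chi_k)$ of $\R\setminus V$, subordinate to intervals of length $\asymp\e^4R$ with bounded overlap, such that $\int\chi_k\asymp\e^4R$. Define $h$ on $\R\setminus V$ by
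$$e^{-h}=\sum_k\frac{\chi_k}{m_k},\qquad m_k=\frac{\int\chi_k\,d\mu'}{\int\chi_k\,dx}.$$
Then $\int\psi e^{-h}d\mu\le\sum_k(\max_{\operatorname{supp}\chi_k}\psi)\int\chi_k$, which gives (2). By convexity, $e^h\le\sum m_k\chi_k$. So each component $I$ of $\R\setminus V$ satisfies
\begin{equation}\label{gap}
\int_Ie^h\le\mu'(I)\le(1+c\e)L/n.
\end{equation}
By \eqref{Ebound}, on $\R\setminus V$ we have $|h-h_0|\le5\Lambda$ and $R|h'|+R^2|h''|\le\e^{-c}$.

Let $\omega_z$ be the harmonic measure of $\HH$ at $z$. We claim that
$$\int e^{d_\HH(\hat z,\hat\xi)/4}\,d\omega_z(\xi)\lesssim n.$$
Normalize $x=0$ and $R(z)=1$. The integrand is $\lesssim(1+|\xi|)^{1/2}R(\xi)^{-1/4}$. It is bounded where $|\xi-z|\le\frac12$. Elsewhere the Poisson kernel is $\lesssim(1+|\xi|)^{-2}$, and we use $R(\xi)^{-1/4}\le\sum_{v\in V}|\xi-v|^{-1/4}$. This proves the claim. It follows that $\int e^{|h-h_0(z)|/6}d\omega_z\lesssim\e^{-2}$. By Jensen's inequality, every Borel set $S\subset\R$ satisfies
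\begin{equation}\label{bmo}
\int_S|h-h_0(z)|\,d\omega_z\lesssim\omega_z(S)\big(\Lambda+|\log\omega_z(S)|\big).
\end{equation}
Extend $h$ by its Poisson integral. Then \eqref{bmo} gives $|h-h_0|\lesssim\Lambda$ and $y|\nabla h|\lesssim\Lambda$ on $\HH$. The rest of (1) follows from the boundary gradient estimate for harmonic functions and from \eqref{Ebound}. Also $Re^h\le\e^{-c}E$, which tends to $0$ at each $v_j$.

Finally, let $z=x+i\e'R(x)$ with $x\in I$, and let $S=\{\xi:|\xi-x|\le\e R(x)\}\subset I$. Then $\omega_z(\R\setminus S)\lesssim\e$. By \eqref{bmo} and Jensen's inequality,
$$e^{h(z)}\le(1+c\e\Lambda)\int_Se^h\,d\omega_z.$$
For $\xi\in S$, the density of $\omega_z$ at $\xi$ is at most $1+c\e$ times the density of $\omega_{\xi+i\e'R(\xi)}$ at $x$. Integrating over $x\in I$ and using \eqref{gap}, we obtain the length bound in (3).
\end{proof}

\subsection{A maximum principle}
Let $\rho$ be a smooth radial probability density on $\R^2$ which is positive exactly on $D$. Put $\rho_r=r^{-2}\rho(\cdot/r)$.

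\begin{prop}\label{max}
There is $s\in[\e/2,\e]$ such that $(f*\rho_{sy})(z)\le(1+c\eta)e^{h(z)}$ for all $z\in U$.
\end{prop}

\begin{proof}
Set $F=fe^{-h}$, $F_r=F*\rho_r$, $\kappa=\Lambda^{-2}$ and $\lambda(z)=\e^3R(z)$. By Lemma \ref{harm}(1), Lemma \ref{interior} applies on all balls $B(z,r)$ with $r\le3\kappa y$. Fix a smooth probability density $\chi$ on $\R$ which is positive exactly on $(-1,1)$, write $\chi_\lambda=\lambda^{-1}\chi(\cdot/\lambda)$, and define
$$W(z)=\int F_{\kappa y}(z+\lambda(z)\xi)\,\chi(\xi)\,d\xi .$$

\emph{Step 1.} Let $A'=17A+27$. We claim that
\begin{equation}\label{near}
W(z)\le1+c\eta\qquad\text{if }y\le\e^{A'}R(z).
\end{equation}
Let $p$ be the vertical marginal of $\rho_{\kappa y}(\cdot-z)$, and let $\psi=(\chi_\lambda+\e\chi_{4\lambda})(\cdot-x)$ with $\lambda=\lambda(z)$. Since $y$ is much smaller than $\e\lambda$, the function $\psi$ dominates all translates of $\chi_\lambda(\cdot-x)$ by at most $\kappa y$. Hence $W(z)\le\int\psi(x')p(y')F(z')\,dz'$.

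Put $r=\e^{A+3}R(z)$. Split $\psi$ by a partition of unity into $O(\lambda/r)$ pieces supported in intervals of radius $r$ with bounded overlap. On the concentric half-discs of radius $4r$, the oscillation of $h$ is $O(\e^3)$. Apply Lemma \ref{boundary} at scale $r$, with $t=y/3r$, to $\lambda$ times each piece. Summing, we get
$$W(z)\le\int\psi e^{-h}d\mu+\frac{c\eta}\lambda\Big(\int_{x-5\lambda}^{x+5\lambda}e^{-h}d\mu+t^{1/8}\,\frac\lambda r\,\e^{-A}R(z)\Big).$$
As $t^{1/8}\le\e^{2A+3}$, Lemma \ref{harm}(2) gives \eqref{near}.

\emph{Step 2.} We claim that for all $z\in\HH$,
\begin{equation}\label{submean}
W(z)\le\av_{\partial B(z,\kappa y)}W+\e_1\sup_{B(z,6\kappa y)}W.
\end{equation}
Let $\varphi$ be the convolution of $\frac1{2\pi}\log|\cdot|$ with
$$\av_{z'\in\partial B(z,\kappa y)}\rho_{\kappa y'}(\cdot-z')-\rho_{\kappa y}(\cdot-z).$$
The mean of a subharmonic function over $\partial B(z,\kappa y)$ is at most its integral against the first density, and at least its integral against the second, with equality for harmonic functions. Hence $\varphi\ge0$, and $\varphi$ is supported in $B(z,3\kappa y)$. By scaling, $|D^j\varphi|\lesssim(\kappa y)^{-j}$. Apply Lemma \ref{interior} to the translates of $\varphi$ by $\lambda(z)\xi$ and integrate against $\chi$. The error is $\e_1Q(z)$, where
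$$Q(z)=\int\chi(\xi)\av_{B(z+\lambda(z)\xi,\,6\kappa y)}F\;d\xi.$$
Since $\lambda$ is $\e^3$-Lipschitz, replacing $\lambda(z)$ by $\lambda(z')$ in the term belonging to $z'$ costs $O(\e^3Q(z))$. Covering $B(z,6\kappa y)$ by boundedly many balls of radius $\kappa y/4$, we see that $Q(z)\lesssim\sup_{B(z,6\kappa y)}W$. This proves \eqref{submean}.

\emph{Step 3.} For $v\in V$, consider the increments of $\log y-\log|z-v|$ from $z$ to the points of $\partial B(z,\kappa y)$. They have modulus at most $3\kappa$ and mean at most $-\kappa^2/4$. Using $e^u\le1+u+u^2$ for $|u|\le1$ and Jensen's inequality, we find that for $0<\alpha<1$ the function
$$P(z)=\Big(\sum_{v\in V}\Big(\frac{2\e^{-A'}y}{|z-v|}\Big)^{1/100}\Big)^\alpha$$
satisfies $\av_{\partial B(z,\kappa y)}P\le(1-\alpha\kappa^2/1000)P(z)$. Choose $\alpha=2000\,\e_1/\kappa^2$, with $\e_1$ from \eqref{submean}. On $U'=\{y\ge\e^{A'}R/2\}$ we then have $1\le P\le1+\eta$.

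By Lemma \ref{harm}(1), $S=\sup_{U'}W/P$ is finite. Where $y\ge\e^{A'}R$, inequality \eqref{submean} gives $W/P\le(1-\e_1/2)S$. So the supremum is approached in the region covered by \eqref{near}. Thus $W\le1+c\eta$ on all of $\HH$, and $Q\lesssim1$.

\emph{Step 4.} Let $z\in U$. Then $\lambda(z)\le\e y$. From $Q(z)\lesssim1$ we get $F_r(z)\lesssim1$ for $\kappa y\le r\le4\kappa y$, and $F_{\kappa y}(z)\le W(z)+c\e/\kappa$. For $r\le\kappa y$, the function $\rho_r-\rho_{r/2}$ is the Laplacian of a non-negative function supported in $\bar B(0,r)$. So Lemma \ref{interior} gives
$$F_{r/2}(z)\le F_r(z)+\e_1F_{4r}(z).$$
After $O(\Lambda)$ iterations we reach $F_{sy}(z)\le1+c\eta$, with $s\in[\e/2,\e]$ independent of $z$. On $B(z,sy)$ the oscillation of $h$ is $O(\e\Lambda)$.
\end{proof}

\subsection{Conclusion}
\begin{proof}[Proof of Theorem \ref{main}]
The surface $(U,e^h|dz|)$ is flat and homeomorphic to $D$. The completion of a non-positively curved length space homeomorphic to $D$ is $\CAT$ \cite[Proposition 12.1]{LW}. Call this completion $Y$. By Lemma \ref{harm}(3), the arcs of $\partial U$ have finite length, and the lengths of the circular crosscuts of $U$ around $v_j$ tend to zero. So $z\in U$ converges to a point $p_j\in Y$ as $z\to v_j$, and $d(p_j,p_{j+1})\le(1+c\e\Lambda)L/n$.

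Let $x_j=\gamma(jL/n)$, and let $g$ be the function of Proposition \ref{data}(2) for the point $x_i$. By Proposition \ref{max}, the function $\tilde g(z)=\int g(z+sy\zeta)\rho(\zeta)\,d\zeta$ satisfies $|\nabla\tilde g|\le(1+c\eta)e^h$ on $U$. The energy of $g$ on dyadic half-annuli tends to zero as they approach $v_j$, and the trace of $g$ is continuous. By the Poincar\'e and trace inequalities, $\tilde g(z)\to d(x_i,x_j)$ as $z\to v_j$ vertically. Hence
$$d(x_i,x_j)\le(1+c\eta)\,d(p_i,p_j)\qquad\text{for all }i,j.$$
Rescale $Y$ by $(1+c\e\Lambda)^{-1}$ and apply Lemma \ref{sample}. We obtain $\df(\gamma)\lesssim\eta L$.
\end{proof}

\bigskip
\centerline{\bf Part II. Examples and topology.}

\section{Optimality of the exponents}

\subsection{Almost round curves}
Both examples are continuous Finsler metrics on convex subsets of $\R^2$. For these it is enough to check the isoperimetric inequality for Jordan polygons. Indeed, a closed Lipschitz curve is joined, by an annulus of small area, to a polygon in general position of nearly the same length, and such a polygon splits into Jordan polygons.

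Let $\zeta:\R/2\pi\Z\to\mathbb C$ be a positively oriented Jordan polygon of constant Euclidean speed $r$, enclosing the Euclidean area $\pi r^2(1-\Theta)$. By Hurwitz's identity, its Fourier coefficients satisfy $\sum(k^2-k)|\zeta_k|^2=\Theta r^2$. So after a shift of the parameter,
\begin{equation}\label{hurwitz}
\|\zeta-\zeta_0-re^{it}\|_{W^{1,2}}\lesssim r\sqrt\Theta.
\end{equation}
Write $y_0=\operatorname{Im}\zeta_0$. Below, $\delta>0$ is small and $T=3/\sqrt\delta$.

\subsection{A Finsler strip}
On $\R\times[-1,1]$, give the vector $e^{i\vartheta}$ at $(x,y)$ the length $1+\delta y^2(1-2\cos4\vartheta)$. This defines a norm, with Jacobian $1+2\delta y^2+O(\delta^2)$. We claim that \eqref{iso} holds with $\e=c\delta^2$. If $\Theta$ exceeds a large multiple of $\delta$, there is nothing to prove. Otherwise $r\lesssim1$. By \eqref{hurwitz}, the length of $\zeta$ and the enclosed area are then
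\begin{gather*}
2\pi r\big(1+\delta(y_0^2+r^2/2)+O(\delta\sqrt\Theta)\big),\\
\pi r^2\big(1-\Theta+2\delta(y_0^2+r^2/4)+O(\delta\sqrt\Theta+\delta^2)\big).
\end{gather*}
Here we used that $(y_0+r\sin t)^2$ is orthogonal to $\cos4t$. So $4\pi\cdot\text{area}/\text{length}^2$ is at most $1-\Theta+c\delta\sqrt\Theta+c\delta^2\le1+c\delta^2$.

A path from $(-T,0)$ to $(T,0)$ inside $\{|y|\le\frac12\}$ has length at least $2T(1-\delta/4)$. The broken line through $(0,1)$ is shorter: its length is $2T(1+\delta/18-\delta/3+O(\delta^2))$. Hence a geodesic between these points leaves $\{|y|\le\frac12\}$.

\subsection{A Riemannian plane}
Let $m=\lceil\delta^{-1/2}\rceil$, and consider on $\R^2$ the metric $q(y)|dz|$ with
$$q(y)=1-\frac\delta m\sum_{j=1}^m\beta\big(2^j\big||y|-1\big|\big).$$
Suppose that $\zeta(t_1)$ and $\zeta(t_2)$ lie in a horizontal strip of width $w$, and that $\sin t$ is monotone on $[t_1,t_2]$. By \eqref{hurwitz}, $u=t_2-t_1$ satisfies $u^2\lesssim w/r+\sqrt{u\Theta}$. So $\zeta$ spends time $\lesssim\sqrt{w/r}+\Theta^{1/3}$ in the strip.

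The terms of $q$ with $2^{-j}<r$ therefore shorten $\zeta$ by a relative amount $O(\delta/m+\delta\Theta^{1/3})$, and they do not increase the area. The sum of the other terms is constant up to $O(\delta/m)$ on $\zeta$ and its interior. Hence $4\pi\cdot\text{area}/\text{length}^2$ is at most $1-\Theta+c\delta\Theta^{1/3}+c\delta/m$, and \eqref{iso} holds with $\e=c\delta^{3/2}$.

We have $q=1$ for $|y|\le\frac12$, and $q(1)=1-\delta$. The broken line from $(-T,0)$ to $(T,0)$ through $(\pm T/2,1)$ has length at most $2T+2/T-\delta T<2T$. So again a geodesic between these points leaves $\{|y|\le\frac12\}$.

\subsection{Conclusion}
\begin{proof}[Proof of Theorem \ref{sharp}]
In both examples, the geodesic and its mirror image in the $x$-axis form a degenerate triangle of perimeter $L\asymp\delta^{-1/2}$. It contains two points at distance at least $\frac12$ which have the same comparison point. So the triangle comparison fails by $\gtrsim\sqrt\delta\,L$, and Lemma \ref{root} shows that the defect is $\gtrsim\delta L$. Finally, $\delta\asymp\e^{1/2}$ in the first example and $\delta\asymp\e^{2/3}$ in the second.
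\end{proof}

\section{Contractibility}

\subsection{Constants close to the Euclidean one}
The use of centers below follows the classical argument for sets of small distortion; see \cite[Chapter 1 and Appendix A]{Gro}.

\begin{proof}[Proof of Theorem \ref{top}(1)]
Let $a=1/400$. If $\e_0$ is small, Theorem \ref{main} and Lemma \ref{root} imply the following. For $y,z\in X$, $\lambda\in[0,1]$ and $l>0$ there is a point $m$, on an almost shortest curve from $y$ to $z$, such that
$$d(x,m)^2\le(1-\lambda)d(x,y)^2+\lambda d(x,z)^2-\lambda(1-\lambda)d(y,z)^2+al^2$$
whenever $\diam\{x,y,z\}\le2l$.

For a finite set $S\subset X$ let $r(S)=\inf_{p\in X}\max_{x\in S}d(p,x)$. Choose $p_S$ with $\max_{x\in S}d(p_S,x)^2\le r(S)^2+a(\diam S)^2$. Put $l=\diam S$. Taking for $y,z$ a diametral pair and $\lambda=\frac12$, we get $r(S)^2\le(\frac34+a)l^2$. For $\emptyset\ne S'\subset S$, take $y=p_{S'}$, $z=p_S$ and $\lambda=\frac1{10}$. Then
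$$r(S')^2\le0.9\,r(S')^2+0.1\,r(S)^2-0.09\,d(p_{S'},p_S)^2+2al^2.$$
Hence $d(p_{S'},p_S)^2\le(\frac56+24a)l^2\le0.9\,l^2$.

Let $F$ map the vertices of a simplicial complex to $X$. Send the barycenter of each simplex to $p_S$, where $S$ is the image of its vertex set, and iterate on the barycentric subdivisions. At each step the diameters of the images of vertex sets shrink by the factor $\sqrt{0.9}$. By completeness, $F$ extends continuously to each simplex. The image of a simplex has diameter at most $c$ times that of the image of its vertices, whatever its dimension.

Now Dugundji's construction \cite{Dug} applies. Let $Z'$ be a closed subset of a metric space $Z$, and let $F:Z'\to X$ be continuous. Cover $Z\setminus Z'$ by a locally finite family of open sets $O$ with $\diam O<\dist(O,Z')$. Choose $z_O\in Z'$ with $\dist(z_O,O)\le2\dist(O,Z')$. Extend $O\mapsto F(z_O)$ over the nerve, and compose with a partition of unity. By the diameter bound, this extends $F$ continuously to $Z$. So $X$ is an absolute retract.
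\end{proof}

\subsection{Spheres}
\begin{proof}[Proof of Theorem \ref{top}(2)]
Let $n\ge4$ and $H=\{x\in\R^n:\sum x_i=1\}$. Put
$$\Sigma=\{x\in H:\min x_i=0\},\qquad Y=\{x\in H:\min x_i\le0\}.$$
The nearest point projection onto the simplex is a $1$-Lipschitz retraction $Y\to\Sigma$, so we may construct curves and discs in $Y$. Suppose $x,y\in Y$ have $x_i\le0$ and $y_j\le0<y_i$. For $k\ne i,j$, the broken line from $x$ to $y$ through $y-y_i(e_i-e_k)$ lies in $Y$ and has length at most $4|x-y|$. Thus intrinsic and Euclidean distances are uniformly comparable. The number $C_n=\sup_r\delta_\Sigma(r)/r^2$ is finite, since $\Sigma$ is biLipschitz to $S^{n-2}$. We will show that for $m\ge3$ and $n\ge m^2+m$,
\begin{equation}\label{Cn}
C_n\le\frac9{20\pi}+\frac{c(1+C_n)}{\sqrt m}.
\end{equation}
This implies the assertion.

\emph{Step 1: reduction to $m$ facets.} Let $\gamma:\R/2\pi\Z\to\Sigma$ have constant speed and length $L$. Divide the circle into $m$ equal arcs. Label each arc by an index $i$ such that $\gamma_i$ vanishes at its midpoint, and let $I$ be the set of labels. For $i\in I$, the midpoints of the arcs labelled $i$ cut the circle into intervals $J$. Let $J'$ be $J$ with a piece of length $\pi/m$ removed at each end. Let $\tilde\gamma_i$ vanish on the arcs labelled $i$, and let it be the affine reparametrization of $\gamma_i|_J$ on each non-degenerate $J'$. For $i\notin I$ put $\tilde\gamma_i=\gamma_i$. Then $|\tilde\gamma_i-\gamma_i|^2\le\frac\pi m\int(\gamma_i')^2$ and $\int(\tilde\gamma_i')^2\le2\int(\gamma_i')^2$.

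Let $\Pi:\R^n\to H$ be the projection along $\sum_{i\notin I}e_i$. It preserves the coordinates in $I$. Its linear part increases the lengths of vectors supported in $I$ by adding a vector at most $m^{-1/2}$ times as long. The curve $\Pi\tilde\gamma$ lies in $Y$, has length $\lesssim L$, and is uniformly within $cL/\sqrt m$ of $\gamma$. Connect the two curves by $O(\sqrt m)$ short paths, so as to form loops of length $\lesssim L/\sqrt m$. After projection to $\Sigma$, they are thus joined by an annulus of area $\lesssim C_nL^2/\sqrt m$.

\emph{Step 2: a random filling.} We define $w:D\to\R^n$ with boundary values $\tilde\gamma$. For $i\notin I$, let $w_i$ be harmonic, so that $\int|\nabla w_i|^2\le\int(\gamma_i')^2$. Choose one of the $m$ arcs uniformly at random, and let $i_0$ be its label. For $i\in I$, let $w_i$ vanish on the sectors of the annulus $\{\frac14\le|z|\le1\}$ over the arcs labelled $i$. On each non-degenerate $J'$, with the angle $\vartheta$ measured from its initial point, expand
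$$\tilde\gamma_i=\sum_{j\ge1}a_j\sin(s_j\vartheta),\qquad s_j=j\pi/|J'|\ge\tfrac12 .$$
If $i\ne i_0$, let $w_i=\sum a_j|z|^{s_j}\sin(s_j\vartheta)$ on the sector of the annulus over $J'$, and extend harmonically to the inner disc. If $i=i_0$, let $w_i$ be zero on the inner disc and harmonic on these sectors. At each point some $w_i$ with $i\in I$ vanishes, so $\Pi w$ takes values in $Y$.

Put $b_j=j\pi a_j^2/2$. Then
$$\int_J(\gamma_i')^2=\sum_jb_jt_j,\qquad t_j=\frac{j\pi}{|J|},\qquad\frac1{t_j}\le\frac1{s_j}+\frac2m .$$
Write $s=s_j$ and $q=16^{-s}\le\frac14$. If $i=i_0$, the $j$-th mode contributes $b_j\frac{1+q}{1-q}$ to $\int|\nabla w_i|^2$. If $i\ne i_0$, it contributes $b_j(1-q)$ on the annulus. The energy on the inner disc is at most $\int(\partial_\vartheta w_i)^2d\vartheta$ over its boundary, to which the mode contributes $b_jsq$. The probability that $i=i_0$ is $p\le1-|J'|/2\pi\le1-1/(2s)$. So the expected contribution is at most $b_jG$, where
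$$G=(1-p)(1-q+sq)+p\,\frac{1+q}{1-q}\le2 .$$

We claim that $G\le\frac95s$. For $s\ge1$ this follows from $1-q+sq\le s$ and $\frac{1+q}{1-q}\le\frac53$. For $\frac12\le s\le1$, the function $G$ increases with $p$. Using $\frac2{1-q}\le\frac83$, we get
$$G\le1+q\,\frac{19s-11}{6s}.$$
If $s\le\frac{11}{19}$, then $q\ge\frac15$, so $G/s\le\frac{49s-11}{30s^2}\le\frac95$. If $s\ge\frac{11}{19}$, then $G/s\le\frac{43s-11}{24s^2}\le\frac{19}{11}$. In each case the fraction is decreasing on the relevant interval. This proves the claim, and hence $G\le(\frac95+\frac4m)t_j$.

\emph{Step 3: conclusion.} For some choice of $i_0$ we therefore have
$$\int_D|\nabla w|^2\le\Big(\frac95+\frac4m\Big)\int|\gamma'|^2=\Big(\frac95+\frac4m\Big)\frac{L^2}{2\pi}.$$
The boundary values of each $w_i$ on the sectors and on the inner disc are Lipschitz. Approximating on each piece where $w_i$ is not zero, we can make $w$ Lipschitz with an arbitrarily small change of energy. Up to this change, $w$ differs from the harmonic extension of $\gamma$, which lies in $H$, only in the coordinates in $I$. So applying $\Pi$ adds $O(L^2/\sqrt m)$ to the energy. Area is at most half the energy, whence
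$$\Area(\Pi w)\le\Big(\frac9{20\pi}+\frac c{\sqrt m}\Big)L^2 .$$
Together with the annulus from Step 1, this proves \eqref{Cn}.
\end{proof}

\end{document}
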